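\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cat}{Cat}

\begin{document}

\begin{center}
\LARGE\textbf{Asymptotic classification of the solutions of the\\ string equations with a large parameter}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
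We study the $(p,q)$ string equations with a large parameter. They include the first Painlev\'e hierarchy and have Lax pairs of arbitrary rank. We show that the asymptotic behavior of the solutions divides the whole space of Stokes data into finitely many pieces, labelled by Boutroux curves. The piece of a regular Boutroux curve of genus $g$ is a cell $(\C^*)^{2g}\times\C^{N-g}$, where $2N$ is the order of the equation, and every solution in it has genus $g$ theta function asymptotics. Counting the pieces over finite fields gives a sum rule for Boutroux curves, whose value is a $q$-analogue of the rational Catalan number. When the curves are regular, the number of asymptotic types of genus $g$ is therefore a coefficient of the HOMFLY polynomial of the $(p,q)$ torus knot.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

A basic problem in the exact WKB analysis of Painlev\'e equations \cite{KT,KKNT} is to decide which true solution has which asymptotic behavior as the large parameter $\eta$ tends to infinity. True solutions are labelled by the Stokes data of an associated linear equation. In his study of the parametric Stokes phenomenon, Iwaki \cite{Iw} computed these data for the 1-parameter solutions of the second Painlev\'e equation. In his lists one Stokes multiplier vanishes and the others are affine functions of the free parameter. Thus one asymptotic type occupies an affine line in the space of Stokes data.

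This suggests three questions for equations of higher order. Which asymptotic types are needed to account for every solution? What set of Stokes data belongs to each type? How many types are there? We treat these questions for the string equations, the generalizations of the first Painlev\'e equation to higher order and higher rank.

Let $p,q\ge2$ be coprime, and put $n=p+q$ and $N=(p-1)(q-1)/2$. Let $T$ be the space of complex times $t=(t_j)$, where $0<j<n$ and $p\nmid j$. Put $t_n=p/n$ and $\xi(z)=\sum_{j\le n}t_jz^j$. With $D=\eta^{-1}\partial/\partial t_1$ and $\eta>0$, the string equation is
\[
(S_{p,q}):\quad [L,M]=\eta^{-1},
\]
\[
L=D^p+\lambda_2D^{p-2}+\dots+\lambda_p,\qquad
M=\sum_{j>p}\frac jp\,t_j\,\bigl(L^{(j-p)/p}\bigr)_+ .
\]
The times $t_j$ with $j<p$ fix the constants of integration, and the resulting system has order $2N$. For $(p,q)=(2,3)$ and $t_3=0$, the function $\lambda=-\lambda_2/2$ solves $\lambda''=\eta^2(6\lambda^2+2t_1)$. For $p=2$ we obtain the first Painlev\'e hierarchy.

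The solutions are parametrized by a variety $\M$ of Stokes data (Section 2.1). For $s\in\M$ we write $\lambda_j(t,\eta;s)$ for the solution. We write $\psi(x;v)$, $v\in\C^p$, for the solutions of the associated linear system
\begin{equation}\label{lin}
L\psi=x\psi,\qquad \eta^{-1}\partial_x\psi=M\psi .
\end{equation}
Throughout, $s$ is fixed and $\eta\to\infty$.

A \emph{spectral curve} is a plane curve
\begin{equation}\label{curve}
C:\quad P(x,y)=y^p-x^q+\sum_{pi+qj<pq,\ j\le p-2}P_{ij}x^iy^j=0 .
\end{equation}
It is irreducible. Its compact normalization $S$ has genus $g\le N$ and a single point $\infty$ over $x=\infty$. Near that point $x=z^p$ and $y\,dx=d(\xi(z)+O(z^{-1}))$ for a unique $t\in T$, and we say that $C$ lies over $t$.

\begin{defi}
$C$ is a \emph{Boutroux curve} if all periods of $y\,dx$ on $S$ are purely imaginary. In that case let $\Phi=\int y\,dx=\xi+O(z^{-1})$ and $f=\re\Phi$, so that $f$ is single-valued. A Boutroux curve is \emph{regular} if $(x,y,f):S\setminus\{\infty\}\to\C^2\times\R$ is an embedding.
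\end{defi}

A smooth Boutroux curve is regular. A nodal one is regular exactly when the action $\int y\,dx$ between the two preimages of each node has nonzero real part.

\begin{theo}[Classification]\label{A}
Let $t\in T$ be arbitrary.

\noindent{\rm(i)} There are finitely many Boutroux curves over $t$. For each $s\in\M$, exactly one of them, denoted $C(s)$, has the following property. As $\eta\to\infty$ through values for which $t$ is not a pole, there are constants $c_\eta$ such that
\[
\eta^{-1}\log|\psi(x;v)|-c_\eta\longrightarrow u_x(v)\quad\text{in }L^1_{\rm loc}(\C)\qquad(v\neq0),
\]
where $u_x(v)$ is continuous in $x$ and $\{u_x(v):v\neq0\}$ is the set of values of $f$ over $x$.

\noindent{\rm(ii)} If $C$ is a regular Boutroux curve of genus $g$ over $t$, then $\M_C=\{s:C(s)=C\}$ is the image of an injective algebraic morphism
\[
(\C^*)^{2g}\times\C^{N-g}\longrightarrow\M .
\]
\end{theo}

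The first factor in (ii) parametrizes rank one local systems $\LL$ on $S$ with prescribed signs at the ramification points of $x$. Such an $\LL$ determines a finite-gap solution $\lambda_j^{\rm fg}(\tau;\LL)$ of the Gelfand--Dickey hierarchy, and a line bundle $\NN_\tau$ of degree $g-1$ which moves linearly with the times $\tau$ (Section 5.2). For instance,
\[
\lambda_2^{\rm fg}=p\,\partial_{\tau_1}^2\log\theta\Bigl(A(\LL)+\sum_j\tau_jU_j\Bigr)+\text{const},
\]
where $\theta$ is the Riemann theta function of $S$.

\begin{theo}[Asymptotic formula]\label{B}
Let $C$ be a regular Boutroux curve over $t$, and let $s\in\M_C$ have torus coordinate $\LL$. Then, for $2\le j\le p$,
\[
\lambda_j(t+X/\eta,\eta;s)=\lambda_j^{\rm fg}(\eta t+X;\LL)+O(\eta^{-1}).
\]
Here $\eta t$ includes the component $\eta t_n$. The estimate is uniform as long as $X\in T$ is bounded and $\NN_{\eta t+X}$ stays at least a fixed positive distance from the theta divisor.
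\end{theo}

For $g=0$ the theta divisor is empty and the main term is constant. The solutions that converge to it fill an affine space $\C^N$, the counterpart of the line in \cite{Iw}. For $0<g<N$ we obtain partially truncated solutions.

To count the types, put $[m]=1+\kappa+\dots+\kappa^{m-1}$ and define integers $n_g$ by
\begin{equation}\label{cat}
\Cat_{p,q}(\kappa)=\frac{[n-1]!}{[p]!\,[q]!}=\sum_{g=0}^Nn_g\,(\kappa-1)^{2g}\kappa^{N-g}.
\end{equation}
This is possible because $\Cat_{p,q}$ is a palindromic polynomial of degree $2N$.

\begin{theo}[Enumeration]\label{Cc}
{\rm(i)} For every $t\in T$ and every prime power $\kappa$,
\[
\sum_{C}(\kappa-1)^{2g(C)}\,\kappa^{\nu(C)}\,m_C(\kappa)=\Cat_{p,q}(\kappa),
\]
where $C$ runs over the Boutroux curves over $t$. The nonnegative integers $\nu(C)$ and $m_C(\kappa)$ are defined by local data in \eqref{nu} and \eqref{mult}. For regular $C$ they equal $N-g(C)$ and $1$.

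\noindent{\rm(ii)} For $t$ outside a closed set of measure zero and $2g\le n-2$, there are exactly $n_g$ Boutroux curves of genus $g$ over $t$, and they are all regular.

\noindent{\rm(iii)} If $p=2$, or $(p,q)=(3,4)$ or $(3,5)$, then {\rm(ii)} holds for all $g$. For any $(p,q)$, the number is $n_g$ in every genus whenever all Boutroux curves over $t$ are regular.
\end{theo}

For the first Painlev\'e hierarchy $n_g=\binom{N+g+1}{2g+1}$, so the total number of types is the Fibonacci number $F_{2N+2}$. For example, at generic $t$,
\begin{align*}
(2,3):\quad&\M=(\C^*)^2\ \sqcup\ 2\,\C,\\
(2,5):\quad&\M=(\C^*)^4\ \sqcup\ 4\,\bigl((\C^*)^2\times\C\bigr)\ \sqcup\ 3\,\C^2 .
\end{align*}
For $(3,4)$ the numbers $n_0,n_1,\dots$ are $5,10,6,1$, and for $(3,5)$ they are $7,21,21,8,1$. The $n_g$ are known to be the multiplicities of the Severi strata of the singularity $y^p=x^q$, and coefficients of the HOMFLY polynomial of its link \cite{OS,Sh}.

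We have not proved that Boutroux curves with $2g>n-2$ are regular at generic $t$ when $(p,q)$ is arbitrary. In that range the unconditional count is the weighted one of Theorem \ref{Cc}(i). We also do not discuss Borel summability.

\medskip
We now describe earlier work. For the first Painlev\'e equation the classification goes back to Boutroux \cite{Bo} and Kapaev \cite{Ka}; see \cite{FIKN} for the Riemann--Hilbert method. The isomonodromic and semiclassical description of the string equations is due to Moore \cite{Mo}. Special solutions of the $(2,5)$ and $(3,4)$ equations are analyzed in \cite{GKK,Ha}. The recent papers \cite{AMNO,Six} treat Borel summation and the direct monodromy problem for the second order Painlev\'e equations. The existence of Boutroux curves was proved by Bertola \cite{Be} in rank two and by Eynard and Oukassi \cite{EO} in general.

A smooth Boutroux curve is an exact Lagrangian filling (see \cite{Ca}), and embedded fillings give toric charts in spaces of Stokes data \cite{STWZ,CN}. Immersed fillings are studied in \cite{PR}. Combinatorial decompositions into products of tori and affine spaces appear in \cite{HR,Me}. The new point here is that the asymptotics of the differential equation itself produces such a decomposition, with pieces indexed by algebraic curves.

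In the proof we attach to $s$ a harmonic map from the $x$-plane to the space of filtrations of a $p$-dimensional vector space (Section 3). The use of harmonic maps to buildings in WKB problems was proposed in \cite{KNPS}, and our a priori bound follows the pattern of \cite{Si}. In Section 4 we determine all such maps with a given spectral curve. We do this by gluing modulo terms of increasing exponential smallness, a device familiar from sheaf quantization \cite{Gu}. Both steps work over finite fields, and this gives the enumeration. In Section 5 we return to $(S_{p,q})$. No Stokes graph of the higher order equation \eqref{lin} is needed.

\section{Stokes data and Boutroux curves of $(S_{p,q})$}

In this section we recall the Stokes data of $(S_{p,q})$ and prove two properties of Boutroux curves.

\subsection{Stokes data}

Put $\rho=n/p$ and $\varphi_m=(2m+p)\pi/n$ for $m\in\mathbb Z$. Let $z_m(x)$ be the branch of $x^{1/p}$ with
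\begin{equation}\label{zm}
z_m^n=-|x|^\rho e^{i\rho(\arg x-\varphi_m)} .
\end{equation}
Then $z_{m+p}=z_m$. Let $\Sigma_m$ be the sector with bisector $(\varphi_m+\varphi_{m+p-1})/2$ and opening $3\pi/n$.

A \emph{configuration} over a field $k$ is an $n$-periodic sequence of lines $\ell_m$ in $V=k^p$ such that any $p$ consecutive lines span $V$. Let $\M(k)$ be the set of configurations modulo $GL(V)$, and put $\M=\M(\C)$. An automorphism of a configuration acts on $\ell_m$ by a scalar which is both $p$-periodic and $n$-periodic in $m$, so it is a scalar. The space $\M$ is the quotient of the top open positroid variety in ${\rm Gr}(p,n)$ by a free torus action. By Galashin and Lam \cite{GL}, it is a smooth affine variety of dimension $2N$, and
\begin{equation}\label{GL}
\#\M(\F_\kappa)=\Cat_{p,q}(\kappa).
\end{equation}

We use the following classical description of $(S_{p,q})$; see \cite{JMU,Mi,Mo}. The system \eqref{lin} has a formal solution
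\begin{equation}\label{formal}
\hat\psi(z)=z^{-(p-1)/2}e^{\eta\xi(z)}\bigl(1+O(z^{-1})\bigr).
\end{equation}
Its true solutions are entire in $x$ and form a space $V$ of dimension $p$. The lines $\ell_m$ of solutions recessive along $\arg x=\varphi_m$ form a configuration $s$. For $0\ne v\in\ell_j$,
\begin{equation}\label{asym}
\psi(x;v)\sim c(v)\,\hat\psi(z_j),\quad c(v)\neq0,\qquad x\to\infty\text{ in }\Sigma_m,\quad m\le j<m+p .
\end{equation}
The class of $s$ is constant under the Gelfand--Dickey flows in the $t_j$. For each $\eta$, every $s\in\M$ comes from exactly one solution, which is meromorphic in $t\in T$.

\subsection{Boutroux curves}

\begin{lemm}\label{bout}
{\rm(i)} Only finitely many Boutroux curves lie over a given $t$.

\noindent{\rm(ii)} For $t$ outside a closed set of measure zero, every Boutroux curve over $t$ with $2g\le n-2$ is regular.
\end{lemm}

\begin{proof}
Divide the space of polynomials \eqref{curve} into finitely many smooth algebraic pieces, on each of which the normalizations form a smooth family and the preimages of the singular points move holomorphically. The periods of $y\,dx$, and its integrals between these preimages, can be taken along paths that depend semialgebraically on $P$. By \cite{CLR} such integrals are definable in the o-minimal structure $\R_{\rm an,exp}$. Hence the sets of Boutroux curves and of nonregular Boutroux curves are definable. We shall use $C^1$ cell decomposition and definable choice \cite{DM}.

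Along a $C^1$ arc of Boutroux curves in one piece, consider
\[
\Omega=\dot y\,dx-\dot x\,dy=-\dot P\,dx/P_y .
\]
This form is holomorphic on $S\setminus\{\infty\}$ and has polar part $d\dot\xi$ at $\infty$. Its periods are the derivatives of those of $y\,dx$, so they are purely imaginary. These properties determine $\Omega$ from $\dot t$. In particular $\dot t=0$ implies $\dot P=0$. So the definable set of Boutroux curves over $t$ has dimension zero, which proves (i).

For (ii) it suffices to show that the definable set of exceptional $t$ has no interior. Otherwise there is a $C^1$ family of Boutroux curves over an open subset of $T$, with $2g\le n-2$, carrying one of the following:
\begin{itemize}
\item a point $a$ at which $dx=dy=0$;
\item two points $a\neq b$ with the same value of $(x,y,f)$.
\end{itemize}
In the first case $\Omega(a)=0$ for all $\dot t$. In the second case we differentiate $\re\int_b^ay\,dx=0$. The endpoint terms cancel, so $\re\int_b^a\Omega=0$ for all $\dot t$.

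Let $h\in H^0(S,\mathcal O((n-1)\infty))$. After subtracting a polynomial in $x$, its polar part is $\dot\xi$ for some $\dot t$, and then $\Omega=dh$. Thus $dh(a)=0$ for all $h$ in the first case. In the second case, using both $h$ and $ih$, we get $h(a)=h(b)$ for all $h$. Both are impossible, because a divisor of degree $n-1\ge2g+1$ is very ample.
\end{proof}

\section{The filtration attached to Stokes data}

In this section we extend the Stokes filtration from $x=\infty$ to the whole $x$-plane. We fix $t\in T$.

\subsection{$C$-filtrations}

A \emph{filtration} of $V=k^p$ is a function $u:V\to\R\cup\{-\infty\}$ of the form
\[
u\Bigl(\sum c_ie_i\Bigr)=\max\{\mu_i:c_i\neq0\}
\]
for some basis $(e_i)$, which is then called \emph{adapted}. The real numbers $\mu_i$ are the \emph{weights} of $u$, and the subspaces $\{u\le\mu\}$ are its \emph{steps}. For a subspace $W$, let $u(W)$ be the sum of the weights of $u|_W$. It is the maximum of $\sum_{i\in I}\mu_i$ over the sets $I$ that index nonzero Pl\"ucker coordinates of $W$.

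Any two filtrations have a common adapted basis. In such a basis put $d(u,u')^2=\sum(\mu_i-\mu_i')^2$ and $\langle u,u'\rangle=\sum\mu_i\mu_i'$, and write $|u|^2=\langle u,u\rangle$. The filtrations with $\sum\mu_i=0$ form the metric cone $\mathcal B$ over the spherical building of $V$. Its apartments are the sets of filtrations with a given adapted basis. If $d(u,u')$ is less than half of each nonzero gap between weights of $u$, then every step of $u$ is a step of $u'$.

\begin{defi}
Let $C$ be a Boutroux curve. Consider a continuous family of filtrations $u_x$, on an open subset of $\C$, whose weights at $x$ are the values of $f$ over $x$, counted with multiplicity. It is \emph{split} at a point over which $S$ is unramified if there is one basis $(e_i)$, adapted to $u_x$ for all nearby $x$, such that the functions $u_x(e_i)=f_i(x)$ are the $p$ branches of $f$. It is a \emph{$C$-filtration} if it is split outside a discrete set.
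\end{defi}

Define the \emph{level} of an endomorphism $A$ by
\[
\lev_xA=\min_{v\neq0}\bigl(u_x(v)-u_x(Av)\bigr),\qquad \lev_x0=\infty .
\]
Where $u$ is split, $\lev A=\min\{f_j-f_i:A_{ij}\neq0\}$. Isolated points are removable for continuous subharmonic functions. Hence, for every $C$-filtration,
\begin{equation}\label{subh}
u_x(v)\text{ and }u_x(W)\text{ are subharmonic, and }\lev_xA\text{ is superharmonic.}
\end{equation}

Take a locally finite subanalytic triangulation of $\C$ which has the branch points among its vertices and on whose cells the ordering of the $f_i$ is constant. The steps of a continuous family with weights $f_i$ are constant on each cell. Such a family is split on every face. If it is split at one point of an edge, then it is split along the whole open edge. So a $C$-filtration can fail to be split only at the vertices.

Configurations give filtrations near $\infty$, and also near a branch point. To treat both at once, allow $q=1$ until the end of this subsection. Let $F(z)=z^n(1+o(1))$ be holomorphic in a punctured neighborhood of $z=\infty$ or of $z=0$. Given a configuration, define the \emph{model} $u^F$ on $\Sigma_m$ by giving $\ell_j$ the weight $\re F(z_j)$ for $m\le j<m+p$. On $\Sigma_m\cap\Sigma_{m+1}$, close to the puncture, the branch $z_m=z_{m+p}$ has the strictly largest weight. So the two definitions agree there.

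\begin{lemm}\label{circle}
Consider an annulus centered at $x=0$ and sufficiently close to the puncture, depending only on $F$. Let $u$ be a continuous family of filtrations on it whose weights are the branches of $\re F$, and suppose that every $u_x(W)$ is subharmonic. Then $u=u^F$ for a unique configuration.
\end{lemm}

\begin{proof}
By \eqref{zm}, the leading terms of the weights are $-|x|^\rho\cos\rho(\arg x-\varphi_j)$, where $j$ runs over the $p$ indices with $\varphi_j$ nearest to $\arg x$. They increase with $|\arg x-\varphi_j|$. Hence the $l$-th and $(l+1)$-th smallest weights coincide along $n$ disjoint curves. These curves are close to the bisectors of the intervals of $l+1$ consecutive indices. Between two neighboring curves the $l$-dimensional step is a constant subspace $V_I$, where $I$ is an interval of $l$ indices. For $|I|=p$ put $V_I=V$.

Let $|I|=l+1\le p$, and let $I',I''$ be its two subintervals with $l$ elements. The curve separating the regions of $I'$ and $I''$ lies in the region of $I$. So $V_{I'},V_{I''}\subset V_I$. If these two subspaces were equal, then near that curve $u(V_{I'})$ would be the minimum of two harmonic functions which cross, and this is not subharmonic. Thus $V_I=V_{I'}+V_{I''}$. By induction $V_I=\bigoplus_{j\in I}V_{\{j\}}$, and we take $\ell_j=V_{\{j\}}$.
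\end{proof}

In particular, a $C$-filtration on $\C$ equals $u^\Phi$ near $\infty$ for a unique configuration, which we call its configuration.

\subsection{Existence and uniqueness}

\begin{prop}\label{uniq}
Over any field, a configuration belongs to at most one pair consisting of a Boutroux curve $C$ over $t$ and a $C$-filtration on $\C$.
\end{prop}

\begin{proof}
Let $(C,u)$ and $(C',u')$ be two such pairs. The continuous function $\max_{v\ne0}(u_x(v)-u'_x(v))$ is, outside a discrete set, locally a maximum of functions $f_i-f'_j$. So it is subharmonic. It tends to $0$ at infinity, because $\Phi-\Phi'=O(z^{-1})$. Hence $u\le u'$, and by symmetry $u=u'$. The weights determine the curve.
\end{proof}

\begin{lemm}\label{stable}
For any configuration and any subspace $0\neq W\neq V$, the mean of $u^\xi_x(W)$ over $|x|=r$ tends to $+\infty$ as $r\to\infty$.
\end{lemm}

\begin{proof}
Up to $o(|x|^\rho)$ we may replace $\xi$ by $z^n$. The function then has the form $|x|^\rho H(\arg x)$, and subharmonicity gives $H''+\rho^2H\ge0$. So $H$ has positive mean unless the function is harmonic.

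Suppose that it is harmonic. On $\Sigma_m$ it is a maximum of harmonic functions indexed by sets $I$ of $\dim W$ sheets. At a point with distinct weights the maximizing $I$ is unique: it is the set of sheets carrying the weights of $u|_W$. By the maximum principle the same $I$ is the unique maximizer on all of $\Sigma_m$. These sets agree on overlaps. They therefore give a nonempty proper set of sheets invariant under the cyclic monodromy, which is impossible.
\end{proof}

\begin{prop}\label{exist}
Let $k$ be a finite field or $\C$. Every configuration over $k$ is the configuration of a $C$-filtration on $\C$, for some Boutroux curve $C$ over $t$.
\end{prop}

\begin{proof}
Suppose first that $k$ is finite. Then $\mathcal B$ is the tangent cone at a vertex of a locally finite Euclidean building. We use the following facts about harmonic, that is, locally energy minimizing, maps from plane domains to $\mathcal B$; see \cite{GS,KS}.
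\begin{itemize}
\item[(a)] The Dirichlet problem with Lipschitz data is solvable. The Lipschitz constant of a harmonic map $u$ on a disc of radius $r$ is at most $Kr^{-1}\sup|u|$, with the supremum taken over the concentric disc of radius $2r$. Locally uniform limits of energy minimizers are harmonic.
\item[(b)] The distance between two harmonic maps is subharmonic.
\item[(c)] Outside a closed set of Hausdorff dimension zero, a harmonic map locally takes its values in one apartment.
\end{itemize}

\emph{Step 1: an entire harmonic map.} The model $u^\xi$ is a harmonic map to $\mathcal B$ on some region $|x|\ge R_0$. Let $u^R$ solve the Dirichlet problem on $|x|\le R$ with boundary values $u^\xi$. On $R_0\le|x|\le R$ the function $d_R=d(u^R,u^\xi)$ is subharmonic, and it vanishes on the outer circle. Therefore its maximum $a_R$ is attained on $|x|=R_0$, and its circular means are nonincreasing in the radius.

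Suppose that $a_R\to\infty$ along a sequence. On each fixed disc $|u^R|\le a_R+O(1)$. Multiply all weights by $1/a_R$. By (a), a subsequence of $u^R/a_R$ converges locally uniformly to a constant $\zeta\in\mathcal B$ with $|\zeta|=1$. Consequently
\[
d_R-|u^R|\longrightarrow-\langle\zeta,u^\xi\rangle=\sum_j(\zeta_{j+1}-\zeta_j)\,u^\xi(W_j)
\]
locally uniformly. Here $\zeta_1<\zeta_2<\cdots$ are the distinct weights of $\zeta$, and the $W_j=\{\zeta\le\zeta_j\}$ are its nonzero proper steps. The circular means of the left side are nonincreasing, since $|u^R|$ is subharmonic. Those of the right side tend to $+\infty$ by Lemma \ref{stable}. This is a contradiction.

So $a_R$ is bounded. A subsequence of $u^R$ converges to a harmonic map $u:\C\to\mathcal B$ with $d(u,u^\xi)$ bounded near $\infty$.

\emph{Step 2: the curve.} Where $u$ locally lies in an apartment, its coordinates $f_i$ are harmonic. The polynomial $P=\prod_i(y-2\partial_xf_i)$ does not depend on the apartment and has holomorphic coefficients. By (a) its roots are $O(1+|x|^{q/p})$. By (c) and Painlev\'e's removability theorem the coefficients are entire, and hence polynomials.

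In a closed sector where the leading terms of the weights of $u^\xi$ are distinct, $u$ and $u^\xi$ have the same steps for large $|x|$. Their weights differ there by bounded harmonic functions. In a smaller sector this gives $y=d\xi/dx+O(x^{-1})$ for the roots of $P$. Since the roots have sum zero, $P$ defines a spectral curve $C$ over $t$.

Assign the value $f_i(x)$ to the point $(x,2\partial_xf_i)$ of $C$. This defines a single-valued primitive of $\re(y\,dx)$ on $S$ minus a closed set of Hausdorff dimension zero. Every cycle can be moved off that set, so $C$ is a Boutroux curve. The primitive equals $f$, because both have sum zero over the fibers.

Every edge of the triangulation of Section 3.1 contains a point at which (c) applies. Hence $u$ is a $C$-filtration. Its configuration is the given one, since $u$ and $u^\xi$ have the same steps in the sectors above.

\emph{Step 3: the field $\C$.} For fixed $C$, a $C$-filtration with a given configuration is specified by finitely many flags, one for each cell of a triangulation of a large disc. The conditions on them are inclusions between the flags of incident cells, the existence of adapted bases along edges, and agreement with the model on the boundary. These conditions do not depend on $k$.

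By Lemma \ref{bout}(i), the proposition is therefore a single first order sentence of the form $\forall\exists$ in the language of fields. It holds in all finite fields, hence in their algebraic closures, and hence in $\C$ by the Lefschetz principle.
\end{proof}

Let $\M_C(k)\subset\M(k)$ be the set of classes of configurations of $C$-filtrations. By Proposition \ref{uniq} it is in bijection with the set of isomorphism classes of $C$-filtrations on $\C$. For $k$ finite or $k=\C$, we have proved that
\begin{equation}\label{part}
\M(k)=\bigsqcup_C\M_C(k).
\end{equation}
Section 5.1 will show that $\M_C(\C)$ is the set $\M_C$ of Theorem \ref{A}.

\section{Determination of the filtrations with a given Boutroux curve}

In this section we fix a Boutroux curve $C$ and compute $\M_C(k)$. We write $\pi$ for the function $x$ on $S$.

\subsection{Local structure}

Let $A$ be an automorphism of a split germ. If $A_{ij}\neq0$ and $i\neq j$, then $f_j\ge f_i$ near the point, and so $f_j>f_i$ by the maximum principle. Thus $A$ is diagonal modulo endomorphisms of positive level. It follows that the lines $ke_i$ glue to a rank one local system $\LL(u)$ on the part of $S$ over the split points.

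Now let $u$ be any germ of a $C$-filtration at $x_0$. An automorphism $A$ acts on $\LL(u)$ by one scalar near each point of $\pi^{-1}(x_0)$. If all these scalars are $1$, then $\lev(A-1)>0$ on a punctured disc, and hence also at $x_0$ by \eqref{subh}. The converse follows by continuity. So the automorphism group, modulo the elements with $\lev_{x_0}(A-1)>0$, is a subgroup $G(u)$ of $(k^*)^{\pi^{-1}(x_0)}$ containing the scalars. For $k=\F_\kappa$ define
\begin{equation}\label{mult}
m_C(\kappa)=\prod_{x_0\in\C}\ \sum_{u}\bigl[(k^*)^{\pi^{-1}(x_0)}:G(u)\bigr],
\end{equation}
where $u$ runs over the isomorphism classes of germs at $x_0$. The next lemma shows that all but finitely many factors are $1$, and that $m_C=1$ for regular $C$.

\begin{lemm}\label{local}
Suppose that $(x,y,f)$ is an embedding near $\pi^{-1}(x_0)$. Then, over any field, there is exactly one germ of a $C$-filtration at $x_0$ up to isomorphism. It is a direct sum $V=\bigoplus_{a\in\pi^{-1}(x_0)}V_a$, where $V_a$ carries the branches of $f$ near $a$.
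\end{lemm}

\begin{proof}
The steps of $u_{x_0}$ are steps of all nearby $u_x$. Any splitting of the flag of $u_{x_0}$ therefore decomposes the germ according to the values of $f$ on $\pi^{-1}(x_0)$. Let $V'$ be one summand, and let $a_1,\dots,a_l$ be the corresponding points. The numbers $y(a_\alpha)$ are distinct. After renumbering, there is a unit vector $\omega$ with
\[
\re(y(a_1)\omega)<\dots<\re(y(a_l)\omega).
\]

Put $x_\pm=x_0\pm\varepsilon\omega$ with $\varepsilon$ small. Consider broken lines from $x_-$ to $x_+$ which avoid $x_0$ and have directions close to $\omega$. Along them the branches of $f$ near $a_\alpha$ grow strictly more slowly than those near $a_{\alpha+1}$. For $0\ne v\in V'$, the function $u_x(v)$ is locally a maximum of branches. Hence the index $\alpha$ of the branch that realizes it can only increase along the path.

Let $V^+_\alpha$ be the step of $V'$ at $x_+$ which carries the branches with index $\le\alpha$. Let $V^-_\alpha$ be the step at $x_-$ which carries those with index $\ge\alpha$. Along every such path, a nonzero vector of $V_\alpha^+$ has index $\le\alpha$, and a nonzero vector of $V_\alpha^-$ has index $\ge\alpha$. Thus $V^+_\alpha\cap V^-_{\alpha+1}=0$, and the two flags are opposite. So $V'$ is the direct sum of the spaces $V_{a_\alpha}=V^+_\alpha\cap V^-_\alpha$. At a generic $x$ near $x_0$, the function $u_x$ takes disjoint sets of values on the nonzero vectors of these summands. Therefore $u_x$ is the direct sum of its restrictions. By continuity this holds for all $x$ near $x_0$.

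Let $a$ have ramification index $e$. If $e=1$, then $V_a$ is a line. If $e\ge2$, then $y$ is a local coordinate at $a$, and
\[
\Phi-\Phi(a)-y(a)(x-x_0)=c\,(x-x_0)^{(e+1)/e}(1+o(1)),\qquad c\neq0 .
\]
Subtract the common harmonic term from the weights, rescale $x-x_0$, and apply Lemma \ref{circle} with the pair $(e,1)$. It shows that $V_a$ is given by $e+1$ lines in $k^e$, any $e$ of which span. Such a system of lines exists and is unique up to $GL_e(k)$. Conversely, its model extends continuously to $x_0$, since all its weights tend to $f(a)$.
\end{proof}

In the situation of the lemma, the monodromy of $\LL(u)$ around a point of index $e$ is $(-1)^{e-1}$. Indeed, the determinant of the direct image of $\LL(u)$ from a punctured neighborhood of $a$ is the constant system $\det V_a$. In the same way the monodromy around $\infty$ is $(-1)^{p-1}$, for any $C$.

\subsection{Gluing modulo a given level}

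Let $\Delta$ be a closed disc centered at $0$ which contains the zeros of the discriminant of $P$ in its interior. Take it so large that Lemma \ref{circle} applies near $\partial\Delta$ and outside $\Delta$. Then $C$-filtrations near $\Delta$ extend uniquely to $\C$. Each difference $f_j-f_i$ with $i\ne j$ has the form $\re(cx^\rho(1+o(1)))$ with $c\ne0$. So we may also assume:
\begin{equation}\label{bdry}
\begin{gathered}
\text{at a critical point of }(f_j-f_i)|_{\partial\Delta}\text{ with positive value,}\\
\text{the outward derivative of }f_j-f_i\text{ is positive.}
\end{gathered}
\end{equation}

Let $E$ be the set of zeros of the discriminant. By Lemma \ref{local}, all germs outside $E$ are split. Choose an isomorphism class of germs at each point of $E$. Let $\X$ be the stack on $\Delta$ of local systems equipped with a $C$-filtration that has the chosen germs. Its objects exist locally and are locally isomorphic, so $\X$ is a gerbe.

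For $r\ge0$, let $\E_r$ be the sheaf of endomorphisms of level $>r$ of a local object. We have $\E_r\E_{r'}\subset\E_{r+r'}$, and $1+\E_r$ is a normal subgroup of the sheaf of automorphisms. Let $\X_r$ be the quotient gerbe. An object of $\X_r$ consists of local objects of $\X$, together with gluing isomorphisms which are defined and satisfy the cocycle condition modulo $1+\E_r$. For large $r$ we have $\E_r=0$ on $\Delta$, and so $\X_r=\X$.

Let $0<r<r'\le2r$. An object of $\X_r$ on $\Delta$ determines a constructible sheaf of vector spaces
\[
\A=\E_r/\E_{r'}\cong(1+\E_r)/(1+\E_{r'}),
\]
because $1+\E_r$ acts trivially on this quotient. We use the usual obstruction theory for an abelian kernel \cite{Gi}. The obstruction to lifting the object to $\X_{r'}$ lies in $H^2(\Delta,\A)$. If it vanishes, the lifts form a torsor under $H^1(\Delta,\A)$. The automorphisms of a lift which induce the identity in $\X_r$ form $H^0(\Delta,\A)$.

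For distinct points $a,b\in S$ with the same image in $C$, let $i(a,b)$ be the intersection multiplicity of the two branches. Summing over such ordered pairs, put
\begin{equation}\label{nu}
\nu_r=\sum_{f(a)-f(b)>r}i(a,b),\qquad \nu(C)=\nu_0 .
\end{equation}
The $\delta$-invariants of the affine singular points of $C$ have sum $N-g$. If $C$ is regular, all branches are smooth and each unordered pair is counted once in $\nu_0$. Hence $\nu(C)=N-g$ for regular $C$.

The following lemma is the key to the cell structure.

\begin{lemm}\label{coh}
We have $H^0(\Delta,\A)=H^2(\Delta,\A)=0$ and $\dim H^1(\Delta,\A)=\nu_r-\nu_{r'}$.
\end{lemm}

\begin{proof}
\emph{Degree $0$.} A section is represented locally by constant endomorphisms $A$ of level $>r$. Its support is the compact set where $\lev A\le r'$, and on this set $\lev A$ does not depend on the representative. Suppose that the support is not empty, and let $x_1$ minimize $\lev A$ on it. Then $\lev A$ has a positive local minimum on $\Delta$ at $x_1$.

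If $x_1$ is an interior point, then $\lev A$ is constant near $x_1$ by \eqref{subh}. This is impossible, since no difference $f_j-f_i$ is a positive constant. If $x_1\in\partial\Delta$, then some $f_j-f_i$ has a positive local minimum on $\Delta$ at $x_1$, contrary to \eqref{bdry}.

\emph{Degree $2$.} Refine the triangulation of $\Delta$ so that $E$ consists of vertices and the signs of all $f_j-f_i-r$ and $f_j-f_i-r'$ are constant on cells. Then cellular cochains compute the cohomology of $\A$. A linear form on $H^2$ is a family of linear forms $b$ on the stalks over the faces, subject to two conditions. On the stalk over an interior edge, the two adjacent forms agree. On the stalk over a boundary edge, the adjacent form vanishes.

In a split chart the stalk $\A_x$ has a basis of matrix units $E_{ij}$ with $r<f_j(x)-f_i(x)\le r'$. On the faces put
\[
\beta(x)=\max\bigl(\{r\}\cup\{f_j(x)-f_i(x):b(E_{ij})\neq0\}\bigr).
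\]
This does not depend on the chart, since it is the least $\sigma\ge r$ such that $b$ vanishes on the image of $\E_{\sigma,x}$. Near an interior edge there are three relevant cases for a pair $(i,j)$.
\begin{itemize}
\item If $r<f_j-f_i<r'$ on the edge, then $b(E_{ij})$ is the same on both sides.
\item If $f_j-f_i=r'$ on the edge, then this nonconstant harmonic function exceeds $r'$ on one side. There $E_{ij}$ maps to zero. So $b(E_{ij})=0$ on the other side as well.
\item If $f_j-f_i=r$ on the edge, then $E_{ij}$ occurs on one side only. On the other side $f_j-f_i<r$, so including this function in the maximum changes nothing.
\end{itemize}
Thus, away from the vertices, $\beta$ is locally the maximum of $r$ and a fixed set of harmonic functions. So it is a bounded subharmonic function. It equals $r$ on the boundary edges. The finitely many vertices do not affect the maximum principle, and we conclude that $\beta\equiv r$. Hence $b=0$.

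\emph{Degree $1$.} It remains to compute the Euler characteristic, which is the alternating sum over the cells of the dimensions of the stalks. Let $Y$ be the part over $\Delta$ of the normalization of the closure of $\{(a,b):a\neq b,\ \pi(a)=\pi(b)\}$. Put $h(a,b)=f(a)-f(b)$ and $Y'=\{r<h\le r'\}$. The dimension of $\A_x$ is the number of points of $Y'$ over $x$, counted with their ramification indices. Therefore
\[
\chi(\Delta,\A)=\chi(\{h\le r'\})-\chi(\{h\le r\})+\sum_{Y'}\ord dx .
\]

The function $h$ is harmonic, and $2\partial h=(y(a)-y(b))\,dx$. A zero of order $m$ of this form attaches $m$ one-cells to the sublevel set. By \eqref{bdry}, the critical points on the boundary do not change its homotopy type. Hence
\[
\chi(\Delta,\A)=-\sum_{Y'}\ord\bigl(y(a)-y(b)\bigr)=-(\nu_r-\nu_{r'}).\qedhere
\]
\end{proof}

\subsection{The cells and their number}

\begin{prop}\label{cells}
{\rm(i)} For every Boutroux curve $C$,
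\[
\#\M_C(\F_\kappa)=(\kappa-1)^{2g}\,\kappa^{\nu(C)}\,m_C(\kappa).
\]
{\rm(ii)} If $C$ is regular, then $\M_C(\C)$ is the image of an injective morphism $(\C^*)^{2g}\times\C^{N-g}\to\M$. The coordinate in the first factor is the class of $\LL(u)$.
\end{prop}

\begin{proof}
Fix germs $u^{x_0}$ at the points $x_0\in E$. By Section 4.1, an object of $\X_0$ on $\Delta$ consists of two things: a rank one local system $\LL$ on $\pi^{-1}(\Delta\setminus E)$, and for each $x_0\in E$ an isomorphism $\LL\cong\LL(u^{x_0})$ near $\pi^{-1}(x_0)$, given up to $G(u^{x_0})$.

The surface $\pi^{-1}(\Delta)$ has genus $g$ and one boundary component. So the local systems with the required monodromies over $E$ form a nonempty torsor under $(k^*)^{2g}$. For each of them, the isomorphisms form a torsor under $\prod_{x_0}(k^*)^{\pi^{-1}(x_0)}/G(u^{x_0})$. Every object has only scalar automorphisms.

Choose $r_0>0$ with $\nu_{r_0}=\nu_0$. By Lemma \ref{coh}, the functor $\X_r(\Delta)\to\X_{r/2}(\Delta)$ is an equivalence for $0<r\le r_0$. The level is continuous and $\Delta$ is compact. Hence every object, morphism or equality of morphisms in $\X_0(\Delta)$ comes from $\X_r(\Delta)$ for some $r>0$. It follows that $\X_{r_0}(\Delta)\to\X_0(\Delta)$ is an equivalence.

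Now double $r$ repeatedly, starting from $r_0$, until $\X_r=\X$. By Lemma \ref{coh}, at each step every object lifts and the automorphisms remain scalar. Scalars act trivially on the set of lifts. So the isomorphism classes over a given object form an affine space of dimension $\nu_r-\nu_{2r}$. These dimensions add up to $\nu(C)$. Summing over the choices of germs proves (i).

For (ii) there is only one choice of germs, and we carry out the same construction in families. Over a $\C$-algebra $R$, tensor the local objects and their algebras of endomorphisms of level $\ge0$ with $R$. The universal local system gives an object of $\X_0$ over the coordinate ring of $(\C^*)^{2g}$. By compactness it lifts to $\X_r$ for some $0<r\le r_0$.

Suppose that we have an object of $\X_r$ over the coordinate ring $R$ of $(\C^*)^{2g}\times\C^{\nu_0-\nu_r}$ which meets each isomorphism class exactly once. The cellular complex of $\A=\E_r/\E_{2r}$ is a bounded complex of finite free $R$-modules. By Lemma \ref{coh}, its fibers at closed points have cohomology only in degree $1$. So $H^2=0$, and $H^1$ is projective and commutes with base change. Finitely generated projective modules over this ring are free \cite{Sw}.

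Choose one lift to $\X_{2r}$, and twist it by the tautological class on the total space of $H^1$. This gives a family over $(\C^*)^{2g}\times\C^{\nu_0-\nu_{2r}}$ with the same property. After finitely many steps we obtain a family of $C$-filtrations. Its lines $\ell_m$ are line subbundles, so they define a morphism to $\M$. This morphism is injective by Proposition \ref{uniq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cc}]
Part (i) follows from \eqref{GL}, \eqref{part} and Proposition \ref{cells}(i).

Let $b_g$ be the number of Boutroux curves of genus $g$ over $t$, and suppose that those of genus $\le g_0$ are regular. By (i) and \eqref{cat},
\[
\sum_{g\le g_0}(b_g-n_g)(\kappa-1)^{2g}\kappa^{N-g}\equiv0\pmod{(\kappa-1)^{2g_0+2}}
\]
for every prime power $\kappa$. If $g\le g_0$ were minimal with $b_g\neq n_g$, then $\kappa-1$ would divide $b_g-n_g$ for every $\kappa$. This is impossible, so $b_g=n_g$ for $g\le g_0$.

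This proves the last assertion of (iii), and together with Lemma \ref{bout}(ii) it proves (ii). For the pairs listed in (iii) we have $2(N-1)\le n-2$. The remaining curves have $g=N$, so they are smooth and hence regular.
\end{proof}

\section{Asymptotic behavior of the solutions of $(S_{p,q})$}

In this section we show that the filtration governs the true solution. Fix $s\in\M_C(\C)$. Let $u$ be its $C$-filtration, and put $\LL=\LL(u)$.

\subsection{Growth of the solutions of the linear system}

Here $C$ need not be regular.

\begin{prop}\label{growth}
Let $\eta\to\infty$ through values for which $t$ is not a pole. After $\psi$ is multiplied by suitable constants, $\eta^{-1}\log|\psi(x;v)|\to u_x(v)$ in $L^1_{\rm loc}(\C)$ for every $v\neq0$.
\end{prop}

\begin{proof}
Choose a finite set of nonzero vectors which contains an adapted basis of each $u_x$ and a splitting basis at each point outside $E$. Let $Q_\eta(x)$ be the maximum of $|\psi(x;v)|e^{-\eta u_x(v)}$ over this set. In a split chart, $Q_\eta$ is comparable, uniformly in $\eta$, to the maximum over the basis $(e_i)$ alone. By \eqref{asym} it is bounded. We normalize $\psi$ so that $\sup Q_\eta=1$.

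In each chart the functions $\eta^{-1}\log|\psi(x;e_i)|-f_i$ are subharmonic and nonpositive. Pass to a subsequence along which each of them converges, either in $L^1_{\rm loc}$ to a subharmonic function $h_i$, or locally uniformly to $h_i=-\infty$. By the maximum principle, either $h_i\equiv0$ or $h_i<0$ on the whole chart.

In the second case Hartogs' lemma shows that $|\psi(x;e_i)|e^{-\eta f_i}$ is exponentially small on compact sets. A change of chart multiplies $e_i$ by a constant and adds vectors of strictly lower weight, so it preserves this property. The surface $\pi^{-1}(\C\setminus E)$ is connected. Hence either all the $h_i$ vanish, or they are all negative.

Suppose that they are all negative. The function $\max_ih_i=\lim\eta^{-1}\log Q_\eta$ is subharmonic and bounded above on $\C\setminus E$, or is identically $-\infty$. It is therefore a negative constant or $-\infty$. So there is one $c>0$ such that, on each compact subset of $\C\setminus E$, we have $Q_\eta\le e^{-c\eta}$ for large $\eta$. Around a point of $E$ take a disc on which each $u_x(v)$ oscillates by less than $c/2$. The maximum principle for $\psi(x;v)$ gives $Q_\eta\to0$ on this disc too.

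Near $\infty$, choose vectors $v_m\in\ell_m$ whose classes in $\LL$ continue one another. The monodromy is $\pm1$, so the functions $(\psi(x;v_m)e^{-\eta\Phi(z_m)})^2$ form a sectionally holomorphic function of $z$. It is bounded uniformly in $\eta$, and its jumps are $O(e^{-c'\eta|z|^n})$ on overlapping sectors. Subtracting the Cauchy integrals of the jumps changes it by $o(1)$ and makes it holomorphic outside a fixed circle. The maximum principle now gives $Q_\eta\to0$ uniformly near $\infty$ as well. This contradicts $\sup Q_\eta=1$.

Thus all the $h_i$ vanish. For $v=\sum c_ie_i$ one term dominates almost everywhere, so $\eta^{-1}\log|\psi(x;v)|\to u_x(v)$ locally in measure. These functions are subharmonic and locally uniformly bounded above, so they converge in $L^1_{\rm loc}$. The limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The limit in (i) is unique up to an additive constant, so it determines the curve. Part (i) therefore follows from Lemma \ref{bout}(i), \eqref{part} and Proposition \ref{growth}. We also obtain $\M_C=\M_C(\C)$, and (ii) is Proposition \ref{cells}(ii).
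\end{proof}

\subsection{Derivation of the theta function formula}

Now let $C$ be regular. At each ramification point of $\pi$, the system $\LL$ has the same monodromy as $\sqrt{dx}$. The holomorphic sections $\sigma$ of $\LL^*$ for which $\sigma\sqrt{dx}$ is holomorphic at all ramification points, including $\infty$, therefore form a line bundle $\NN$ of degree $g-1$ on $S$. Let $\NN_\tau$ be defined in the same way, except that at $\infty$ we require $\sigma e^{-\sum\tau_jz^j}\sqrt{dx}$ to be holomorphic.

Suppose that $\NN_\tau$ is off the theta divisor, so that $H^0(\NN_\tau)=H^1(\NN_\tau)=0$. Then for $0\le l<p$ there is a unique section of $\NN$ over $S\setminus\{\infty\}$ with
\begin{equation}\label{BA}
\sigma_l=z^{\,l-(p-1)/2}\,e^{\eta\Phi+\sum X_jz^j}\bigl(1+O(z^{-l-1})\bigr),\qquad \tau=\eta t+X .
\end{equation}
Here we use a fixed flat frame of $\LL^*$ near $\infty$. The section $\sigma_0$ is the Baker--Akhiezer function. By Krichever \cite{Kr}, there is a unique operator
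\[
L^{\rm fg}=\partial_{\tau_1}^p+\sum_{j=2}^p\lambda_j^{\rm fg}(\tau;\LL)\,\partial_{\tau_1}^{p-j}
\]
with $L^{\rm fg}\sigma_0=x\sigma_0$, and its coefficients are expressed by the theta function of $S$. This defines the functions in Theorem \ref{B}.

\begin{proof}[Proof of Theorem \ref{B}]
By the Boutroux condition, $e^{\eta\Phi}$ has unitary monodromy. The sections $\sigma_le^{-\eta\Phi}$ depend on $\eta$ only through this unitary character. Under the hypotheses of the theorem they therefore range over a compact family, and all the estimates below are uniform.

\emph{Step 1: the approximate solution away from the branch points.} Remove small discs around the branch points. By Lemma \ref{local}, $u$ is split on the rest of the plane. Cut it into finitely many curvilinear polygons, each with closure in a split chart. Take the unbounded polygons inside the sectors $\Sigma_m$, with unbounded sides bisecting the overlaps $\Sigma_m\cap\Sigma_{m+1}$.

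On a polygon with basis $(e_i)$ and sheets $a_i(x)$, define $\Psi^0(x):V\to\C^p$ by
\[
\Psi^0_l(e_i)=\langle\sigma_l(a_i(x)),[e_i]\rangle,\qquad 0\le l<p,
\]
where $[e_i]$ is the class of $e_i$ in $\LL$. The determinant of this matrix does not depend on the chart. It is holomorphic at the branch points. Indeed, at a point of index $e$ with local coordinate $w$, the factors $w^{-(e-1)/2}$ in $e$ columns are cancelled by the Vandermonde factor $w^{e(e-1)/2}$. By \eqref{BA} the determinant has a nonzero limit at $\infty$, of modulus independent of $\eta$ and $X$. So it is constant.

On a common side of two polygons, scale the two bases to have the same classes in $\LL$. They then differ by $1+A$ with $\lev_xA\ge c(1+|x|^\rho)$ for some $c>0$. Hence
\begin{equation}\label{jump}
\Psi^0_+(\Psi^0_-)^{-1}=I+O\bigl(e^{-c'\eta(1+|x|^\rho)}\bigr).
\end{equation}

\emph{Step 2: the branch points.} In the disc around $x_0$ use the decomposition $V=\bigoplus V_a$ of Lemma \ref{local}. On the summands of rank one, define $\Psi^0$ as before.

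If $a$ has index $e\ge2$, put $w=y-y(a)$. Write the branch as $x-x_0=H'(w)$, where $H$ vanishes to order exactly $e+1$ at $w=0$. The function
\[
\Xi(x,w)=\Phi(a)+(y(a)+w)(x-x_0)-H(w)
\]
has $e$ saddle points $w_i(x)$ near $w=0$, and its critical values are the branches of $\Phi$ near $a$.

Let $B$ be a small disc in the $w$-plane. Let $\Gamma\subset\partial B$ consist of one point in the middle of each of the $e+1$ sectors where $\re H>0$. For $x$ close enough to $x_0$, filter $H_1(B,\Gamma;\C)$ by the infimum, over representing chains, of the maximum of $\re\Xi$. By Morse theory, descending paths $\gamma_i$ through the saddles form an adapted basis with weights $f_i$. This basis can be kept locally constant for $x\ne x_0$. By the last paragraph of the proof of Lemma \ref{local}, this filtered family is isomorphic to $V_a$, and we identify the two.

Write
\[
\langle\sigma_l,[\gamma_i]\rangle=e^{\eta\Phi}\,b_l(w_i)\,H''(w_i)^{-1/2},
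\]
where the square root is fixed by the orientation of $\gamma_i$. By the definition of $\NN$, the function $b_l$ is holomorphic on $B$. It is bounded uniformly in $\eta$. On $V_a$ put
\[
\Psi^0_l(\gamma)=\Bigl(\frac{\eta}{2\pi}\Bigr)^{1/2}\int_\gamma e^{\eta\Xi(x,w)}b_l(w)\,dw .
\]
This is holomorphic in $x$ in the whole disc. On the boundary circle the saddles are nondegenerate. The saddle point method, together with the argument for \eqref{jump}, shows that the jump there is $I+O(\eta^{-1})$.

\emph{Step 3: the true solution.} Apply the small norm theorem for Riemann--Hilbert problems \cite{FIKN}. For large $\eta$ it gives a sectionally holomorphic matrix $Z(x)$ such that $\Psi=Z\Psi^0$ is entire and
\[
Z=I+Z_1x^{-1}+O(x^{-2}),\qquad Z_1=O(\eta^{-1}).
\]
The jumps on the unbounded sides extend to sectors and decay exponentially, so this expansion holds in all directions. The entire function $\det\Psi$ has a nonzero limit at $\infty$, so it is a nonzero constant.

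Suppose that $t+X/\eta$ is not a pole of the solution. Both $\psi$ and the row $\Psi_0$ satisfy \eqref{asym} to leading order. The ratio of their constants $c(v)$ on $\ell_m$ is $n$-periodic in $m$. It is also $p$-periodic, by comparison of the dominant terms on $\Sigma_m\cap\Sigma_{m+1}$. So we may assume that it is $1$. Then $(\psi-\Psi_0)\Psi^{-1}$ is entire and tends to zero at $\infty$. Hence $\psi=\Psi_0$.

Divide the asymptotic series of $\psi$ and of $\sigma_0$ by $z^{-(p-1)/2}e^{\eta\Phi+\sum X_jz^j}$. By the expansion of $Z$, the coefficients of $z^{-1},\dots,z^{-p}$ in the two quotients differ by $O(\eta^{-1})$. Since $D=\partial/\partial X_1$, the equations $L\psi=x\psi$ and $L^{\rm fg}\sigma_0=x\sigma_0$ express $\lambda_j$ and $\lambda_j^{\rm fg}$ by the same differential polynomials in these coefficients.

The construction is holomorphic in $X$ on a polydisc of fixed size around each admissible point. Cauchy's estimates therefore give the stated formula. They also show that the solution has no poles there.
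\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AMNO} M. Alameddine, O. Marchal, N. Nikolaev and N. Orantin, The WKB Riemann--Hilbert problem for the Painlev\'e I system, arXiv:2610.20123.
\bibitem{Be} M. Bertola, Boutroux curves with external field: equilibrium measures without a variational problem, Anal. Math. Phys. 1 (2011).
\bibitem{Six} Borel summation, exact WKB and the direct monodromy problem for the six Painlev\'e equations, preprint, arXiv:2612.07304.
\bibitem{Bo} P. Boutroux, Recherches sur les transcendantes de M. Painlev\'e et l'\'etude asymptotique des \'equations diff\'erentielles du second ordre, Ann. Sci. \'Ecole Norm. Sup. 30 (1913).
\bibitem{Ca} R. Casals, Algebraic and geometric aspects of Demazure weaves, arXiv:2611.17155.
\bibitem{CN} R. Casals and Y. J. Nho, Spectral networks and Betti Lagrangians, arXiv:2504.08144.
\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, Illinois J. Math. 44 (2000).
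\bibitem{DM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).
\bibitem{EO} B. Eynard and S. Oukassi, Existence of Boutroux curves, $g$-functions and spectral networks from Newton's polygon, arXiv:2411.11608.
\bibitem{FIKN} A. Fokas, A. Its, A. Kapaev and V. Novokshenov, \emph{Painlev\'e Transcendents: The Riemann--Hilbert Approach}, Amer. Math. Soc., 2006.
\bibitem{GL} P. Galashin and T. Lam, Positroids, knots, and $q,t$-Catalan numbers, Duke Math. J. 173 (2024); arXiv:2012.09745.
\bibitem{Gi} J. Giraud, \emph{Cohomologie non ab\'elienne}, Springer, 1971.
\bibitem{GKK} T. Grava, A. Kapaev and C. Klein, On the tritronqu\'ee solutions of $P_{\rm I}^2$, Constr. Approx. 41 (2015).
\bibitem{GS} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, Publ. Math. IH\'ES 76 (1992).
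\bibitem{Gu} S. Guillermou, Sheaves and symplectic geometry of cotangent bundles, Ast\'erisque 440 (2023).
\bibitem{Ha} N. Hayford, Asymptotic properties of a special solution to the $(3,4)$ string equation, arXiv:2507.22646.
\bibitem{HR} M. Henry and D. Rutherford, Ruling polynomials and augmentations over finite fields, J. Topol. 8 (2015).
\bibitem{Iw} K. Iwaki, Parametric Stokes phenomenon for the second Painlev\'e equation with a large parameter, arXiv:1106.0612.
\bibitem{JMU} M. Jimbo, T. Miwa and K. Ueno, Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I, Physica D 2 (1981).
\bibitem{Ka} A. Kapaev, Asymptotics of solutions of the Painlev\'e equation of the first kind, Differential Equations 24 (1988).
\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, Comm. Math. Phys. 336 (2015).
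\bibitem{KKNT} T. Kawai, T. Koike, Y. Nishikawa and Y. Takei, On the Stokes geometry of higher order Painlev\'e equations, Ast\'erisque 297 (2004).
\bibitem{KT} T. Kawai and Y. Takei, \emph{Algebraic Analysis of Singular Perturbation Theory}, Amer. Math. Soc., 2005.
\bibitem{KS} N. Korevaar and R. Schoen, Global existence theorems for harmonic maps to non-locally compact spaces, Comm. Anal. Geom. 5 (1997).
\bibitem{Kr} I. Krichever, Methods of algebraic geometry in the theory of non-linear equations, Russian Math. Surveys 32 (1977).
\bibitem{Me} A. Mellit, Cell decompositions of character varieties, arXiv:1905.10685.
\bibitem{Mi} T. Miwa, Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions, Publ. RIMS 17 (1981).
\bibitem{Mo} G. Moore, Geometry of the string equations, Comm. Math. Phys. 133 (1990); Matrix models of 2D gravity and isomonodromic deformation, Prog. Theor. Phys. Suppl. 102 (1990).
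\bibitem{OS} A. Oblomkov and V. Shende, The Hilbert scheme of a plane curve singularity and the HOMFLY polynomial of its link, Duke Math. J. 161 (2012).
\bibitem{PR} Y. Pan and D. Rutherford, Augmentations and immersed Lagrangian fillings, J. Topol. 16 (2023).
\bibitem{Sh} V. Shende, Hilbert schemes of points on a locally planar curve and the Severi strata of its versal deformation, Compos. Math. 148 (2012).
\bibitem{STWZ} V. Shende, D. Treumann, H. Williams and E. Zaslow, Cluster varieties from Legendrian knots, Duke Math. J. 168 (2019).
\bibitem{Si} C. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, J. Amer. Math. Soc. 1 (1988).
\bibitem{Sw} R. Swan, Projective modules over Laurent polynomial rings, Trans. Amer. Math. Soc. 237 (1978).
\end{thebibliography}

\end{document}
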